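# On computing the integral points on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale's fifth problem asks whether the solvability of $f(x,y)=0$ in integers can be decided in exponential time. We prove that all integer solutions can be listed in exponential time whenever the curve is absolutely irreducible and has at least three points at infinity. Neither the degree nor the genus is restricted. This answers Smale's question for every polynomial with squarefree leading form. The proof combines a height bound, obtained on a generalized Jacobian without using the Mordell–Weil group, with a search based on the linear forms of Corvaja and Zannier.

## §0. Introduction and statements

In [CZ1] Corvaja and Zannier derived Siegel's theorem from the Subspace Theorem, starting from curves with at least three points at infinity. In [CZ2] they carried the method over to surfaces. As they point out, it gives no way of locating the integral points. The fifth of Smale's problems [Sm] asks for much more than effectivity: can one decide whether $f(x,y)=0$ has an integer solution in time $2^{s^c}$, where $s$ is the size of $f$ and $c$ is absolute? The degree is part of the input.

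We answer this question under the three-point hypothesis of [CZ1]. For $f\in\mathbf Z[x,y]$ of degree $d\ge1$, with largest coefficient $H$ in absolute value, put
$$s=d+\log 3H.$$
This is polynomially equivalent to Smale's size. Points at infinity are counted on the nonsingular projective model, and time means bit operations.

**Theorem 1.** *There are an absolute constant $c$ and a deterministic algorithm with the following property. Given an absolutely irreducible $f\in\mathbf Z[x,y]$ whose curve has at least three points at infinity, the algorithm lists all integer solutions of $f(x,y)=0$ in time at most $2^{s^c}$.*

**Corollary 1.** *Smale's fifth problem has a positive answer for the class of all $f\in\mathbf Z[x,y]$ whose homogeneous part of highest degree is squarefree.*

There are two difficulties. The first is to bound the solutions, with control of the dependence on the degree. This is our main result.

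**Main Theorem.** *There is a computable absolute constant $c$ such that, for $f$ as in Theorem 1, every integer solution satisfies*
$$\log\max(1,|x|,|y|)\le 2^{s^c}.$$

The second difficulty is that this bound leaves doubly exponentially many candidates. Here we use the functions of [CZ1] with large order at a point at infinity, and apply lattice reduction to them in place of the Subspace Theorem. Each dyadic range for $x$ is then searched in time polynomial in $s$ and $\log|x|$.

## §1. Remarks and examples

**Example 1.1.** Corollary 1 concerns the equations $F(x,y)=G(x,y)$, where $F$ is a squarefree form and $G$ is any polynomial of smaller degree. For constant $G$ and $\deg F\ge3$ these are Thue equations, to which Baker's method applies.

For other $G$, the usual form of that method needs two independent units on the affine curve or on an unramified cover (Bilu [Bi]). See [CLZ] for cases where this condition can be met, and [LP] for obstructions to it. Bounds from abelian logarithms depend on a basis of the Mordell–Weil group; see [M] and its references, and [H] for another approach with such a dependence. We use neither units on the curve nor a Mordell–Weil basis.

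In December 2026 effective forms of Vojta's conjecture were announced by Alpöge and a collaborator, and in the preprint [O]. We know these works only through accounts such as [M] and [T]. They would give a computable bound for each curve in Theorem 1. The accounts do not say how that bound grows with the degree, which is essential for Smale's problem. The contribution here is this growth estimate together with the search. Nothing from those works is used.

**Example 1.2.** We do not solve Smale's problem in full. Lemma 2.4 below also settles curves with two points at infinity, unless these are real and conjugate over $\mathbf Q$. That case and the case of a single point at infinity remain. An instance is $y^a=x^b+(\text{terms of lower weight})$, with $a,b$ coprime. An unramified cover restores three points at infinity, but we cannot construct its twists in exponential time, nor keep our height bound over its field of definition.

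Several ideas in the proof are borrowed. Division on the Jacobian is Siegel's. Replacing a product of units by a power of a single unit comes from Bombieri [Bo] and Bilu–Bugeaud [BBu]. The determinant is of the type introduced by Laurent [L], and the zero estimate is Philippon's [P]. Elkies [E] used lattice reduction to find points near curves.

## §2. Tools on heights and algebraic functions

We view $\overline{\mathbf Q}$ inside $\mathbf C$. For a place $w$ of a number field $k$, the absolute value $|\cdot|_w$ extends a standard one on $\mathbf Q$, and $d_w=[k_w:\mathbf Q_w]/[k:\mathbf Q]$. We write $h$ for the absolute logarithmic height, with $h(\infty)=0$. Every $O(1)$ is absolute and computable.

The *size* of a polynomial over $\overline{\mathbf Q}$ is the maximum of $2$, its degree and the affine height of its coefficient vector.

Let $F\in\overline{\mathbf Q}[x,y]$ be irreducible and monic in $y$, of size at most $B$, and let $Y$ be the nonsingular projective model of $F=0$. We use the following terms on $Y$.

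- A function has size at most $B$ if it is a quotient of two polynomials of size at most $B$.
- A point $R$ has size at most $B$ if $h(x(R))\le B$.
- A divisor $\sum n_RR$ has size at most $B$ if its points do and $\sum|n_R|\le B$.

We use Eisenstein's theorem in the following form ([BBo]). Let $y=\sum a_it^i$ be a Puiseux expansion at a point $R$ of size at most $B$, where $t$ is a root of $x-x(R)$ or of $1/x$. Then there are $A_w\ge1$ with
$$|a_i|_w\le A_w^{|i|+1},\qquad \sum_w d_w\log A_w\le B^{O(1)}.\tag{2.1}$$

**Lemma 2.1.** *(i) Let $\varphi,\psi$ have size at most $B$, with $\psi$ nonconstant. They satisfy an irreducible relation of size $B^{O(1)}$, and $h(\varphi(R))\le B^{O(1)}(h(\psi(R))+1)$ for all $R\in Y(\overline{\mathbf Q})$.*

*(ii) If the divisor $Z$ has size at most $B$, then $L(Z)$ has a basis of size $B^{O(1)}$, defined over any common field of definition of $F$ and $Z$.*

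*Proof.* The relation in (i) comes from resultants and Gelfond's inequality for factors. The height bound follows by specializing it, after replacing $\psi$ by $1/\psi$ at a pole.

Part (ii) is a form of Schmidt's theorem [S]. Write $Z=\sum n_RR$, and let $p=\prod(x-x(R))^{n_R}$, over the $R$ with $n_R>0$ and $x(R)\ne\infty$. If $\varphi\in L(Z)$, then $p\varphi$ is integral over $\overline{\mathbf Q}[x]$. Writing $F(x,T)/(T-y)=\sum b_iT^i$, we have
$$F_y\,p\varphi=\sum_i\operatorname{Tr}(p\varphi b_i)\,y^i .$$
This is a polynomial of degree $B^{O(1)}$.

Membership in $L(Z)$ amounts to lower bounds for the order of this polynomial at the points above $\infty$, above $x(\operatorname{Supp}Z)$ and above the zeros of the discriminant. These are $B^{O(1)}$ linear equations. By (2.1) their coefficients have height $B^{O(1)}$. Cramer's rule shows that the reduced echelon basis of the solution space has the required properties. ///

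**Lemma 2.2.** *Let $\varphi\neq0$ and $\psi_1,\dots,\psi_4$ have size at most $B$. Suppose that $\operatorname{div}\varphi+\sum b_i(\psi_i)_\infty\ge0$, with integers $|b_i|\le B$. Then, away from the poles of these functions,*
$$\log|\varphi(R)|_w\le\sum_i b_i\log^+|\psi_i(R)|_w+c_w,$$
*where $c_w\ge0$ and $\sum d_wc_w\le B^{O(1)}$.*

*Proof.* It suffices to bound each product $\varphi\prod_{i\in I}\psi_i^{|b_i|}$, where $I$ is a set of indices with $b_i<0$. So we may assume that all $b_i\ge0$.

Choose integers $|a_i|\le B^{O(1)}$ such that $\psi=\prod(\psi_i-a_i)^{b_i}$ has polar divisor $\sum b_i(\psi_i)_\infty$. If this divisor is zero, $\varphi$ is constant. Otherwise the relation of Lemma 2.1(i) has the form
$$\varphi^n+p_1(\psi)\varphi^{n-1}+\dots+p_n(\psi)=0,\qquad \deg p_i\le i.$$
The usual bound for the roots of a polynomial concludes the proof. ///

**Lemma 2.3.** *If $\varphi,\psi$ are nonconstant and have size at most $B$, then*
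$$h(\varphi(R))\le 2\,\frac{\deg\varphi}{\deg\psi}\,h(\psi(R))+B^{O(1)}.$$

*Proof.* Put $m=1+\operatorname{genus}(Y)$, $a=m\deg\psi$ and $b=2m\deg\varphi$. The space $L(b(\psi)_\infty-a(\varphi)_\infty)$ contains a nonzero $u$ of size $B^{O(1)}$. Apply Lemma 2.2 and the product formula to $u(R)$. The zeros and poles of $u,\varphi,\psi$ are covered by Lemma 2.1(i). ///

We now turn to an absolutely irreducible $f\in\mathbf Z[x,y]$. A number is called *small* if it is at most $s^{O(1)}$, and *moderate* if it is at most $\exp(s^{O(1)})$. Polynomials, functions, points and divisors are called small or moderate according to their size. The letter $\Gamma$ denotes a moderate number, which may change from line to line.

After a substitution $x\mapsto x+ay$ with $0\le a\le d$ and a rescaling of $y$, we may assume that $y^d$ has coefficient $1$ in $f$. This changes $s$ polynomially and loses no integer solution. Then $|y|\le\Gamma\max(1,|x|)$ on the curve. Treating $f(-x,y)$ separately, we consider only $x\ge0$.

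Let $C$ be the nonsingular model and $g$ its genus. The function $x$ has degree $d$, and its poles are the points at infinity. For each such point $R$, Lemma 2.1(ii) gives a small function $\psi_R$, defined over $\mathbf Q(R)$, with polar divisor $(2g+1)R$.

**Lemma 2.4.** *There is a moderate $\Gamma_0$ such that the following hold for every integer solution $P=(x,y)$ with $x>\Gamma_0$.*

*(i) We have $y=\eta(t)$, where $\eta$ is a Puiseux series with real coefficients at a real point at infinity $Q$, and $t=x^{-1/e}>0$ with $e=-\operatorname{ord}_Qx$.*

*(ii) Put $\Lambda=-\log t$. Let $R$ be a point at infinity and $w$ a place of a number field containing $\mathbf Q(R)$. Put $\epsilon_w(R)=1$ if $w$ comes from a complex embedding taking $R$ to $Q$, and $\epsilon_w(R)=0$ otherwise. Then*
$$\bigl|\log^+|\psi_R(P)|_w-(2g+1)\epsilon_w(R)\Lambda\bigr|\le c_w,$$
*where $\sum d_wc_w$ is small.*

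*(iii) All points at infinity are conjugate over $\mathbf Q$.*

*Proof.* The Galois group permutes the $d$ expansions of $y$ at infinity, so each has coefficients in a field of degree at most $d$. By (2.1) they converge for $x>\Gamma$. They give the $d$ roots of $f(x,\cdot)$, which are distinct for $x>\Gamma$. If $\eta(t)$ is real, then $\bar\eta(t)=\eta(t)$ forces $\bar\eta=\eta$. This proves (i).

Let $G$ be a small polynomial over a field of degree at most $d$, not vanishing on $C$. The $i$-th coefficient of $G(t^{-e},\eta(t))$ is at most $\Gamma^{|i|+1}$ in absolute value. By Liouville's inequality the first nonzero one is at least $1/\Gamma$. Hence, for $x>\Gamma$, the number $\log|G(P)|$ differs from $-\Lambda\operatorname{ord}_QG$ by a small amount.

Applied to the numerators and denominators of the conjugates of $\psi_R$, this gives (ii) for archimedean $w$. For finite $w$, use Lemma 2.2 and $|x|_w\le1$.

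If $R$ is not conjugate to $Q$, then (ii) shows that $h(\psi_R(P))$ is small. So is $\log x$, by Lemma 2.1(i). Enlarging $\Gamma_0$ gives (iii). ///

Finally, suppose $g\ge1$. Fix a point at infinity $Q_0$ and identify $C$ with its image in the Jacobian $A$ under $R\mapsto R-Q_0$. Let $W=C+\dots+C$, with $g-1$ terms, be the theta divisor.

**Lemma 2.5.** *Let $N$ and $l$ be moderate positive integers.*

*(i) Every point of $A[N]$ is a sum of at most $g$ moderate points of $C$.*

*(ii) Let $z\in A$ be a combination, with moderate integer coefficients, of a small number of moderate points of $C$. If the set $\{R\in C: lR\in z+[N]W\}$ is finite, its points are moderate.*

*Proof.* We use the following consequence of the arithmetic Bézout inequality and the theory of Chow forms ([KPS, §§1–2]). Take an irreducible component of the zero set of any family of polynomials of size at most $B$ in $n$ variables. This component, and the closure of any coordinate projection of it, is the zero set of polynomials of size $(nB)^{O(n)}$. If it is a point, its height satisfies the same bound.

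Call a closed set in a small number of variables *moderate* if it is a finite union of zero sets of moderate polynomials. For products of projective spaces we use affine charts. The property survives intersections and a bounded number of passages to components or projections.

Embed $C$ in $\mathbf P^{2g}$ by a small basis of $L(3gQ_0)$. The image is moderate. By Lemma 2.1(i), a point has moderate projective height exactly when it is moderate. Consider
$$\mathcal H=\{(R_i)\in C^{3g}:\ R_1+\dots+R_{3g}=0\text{ in }A\}.$$
It is finite and flat over the linear system $|3gQ_0|$, so the $R_i$ are generically distinct on each component. Distinct points $R_i$ belong to $\mathcal H$ exactly when they lie in a hyperplane. Thus $\mathcal H$ is a union of components of a determinantal locus, and is moderate.

Now let $n$ be small and let $b_1,\dots,b_n$ be moderate integers. By repeated doubling, $\sum b_iR_i$ is obtained from $0$ and the $R_i$ by a small number of steps $(z',z'')\mapsto -z'-z''$. Represent each intermediate result by $g$ new points of $C$. Each step is then a condition of membership in $\mathcal H$. A single projection shows that
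$$\{(R_i)\in C^n:\ \textstyle\sum b_iR_i=0\}$$
is moderate. Fixing some coordinates and projecting to one factor gives (ii).

For (i), write a nonzero $\omega\in A[N]$ as $R_1+\dots+R_n$ with $n\le g$ minimal. This divisor does not move, for otherwise it would be equivalent to one containing $Q_0$. So $(R_i)$ is an isolated solution of $N\sum R_i=0$, and is moderate. ///

## §3. Proofs

We prove the Main Theorem first, and then Theorem 1 and its corollary.

*Proof of the Main Theorem.* Here is the plan. A large solution is close to a point at infinity $Q_0$. Two other points at infinity define an extension $G$ of $A$ by $\mathbf G_m$, to which the solution lifts. Since the solution is integral, the toric part of its height can be removed by a power of one unit $\xi$.

Division by $N$ on $A$ reduces the remaining height by the factor $N^2$ and preserves the closeness. It replaces $Q_0$ by $N^{2g}$ points. We compensate by using functions of high degree along $\mathbf G_m$, which costs little because the line bundle defining $G$ is numerically trivial. A nonzero determinant then violates the product formula.

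**Step 1: parameters.** Let $P$ be a solution with $x>\Gamma_0$, and take $Q,\Lambda,\epsilon_w$ from Lemma 2.4. We must show that $\Lambda$ is moderate, so we may assume that it exceeds each moderate bound which arises.

Put $Q_0=Q$ and choose two further points at infinity $Q_1,Q_2$. Let $k=\mathbf Q(Q_0,Q_1,Q_2)$, and let $v$ be the place given by $k\subset\mathbf C$. Then $[k:\mathbf Q]\le d^3$ and $d_v\ge d^{-3}$. Put
$$\ell_w=\epsilon_w(Q_1)-\epsilon_w(Q_2)\in\{0,\pm1\}.$$
We have $\ell_v=0$. By Lemma 2.4(iii), the vector $(\ell_w)$ is nonzero and $\sum d_w\ell_w=0$.

Define the moderate integers
$$q=g+2,\qquad c_0=3^gq!,\qquad K=5qc_0,\qquad L=qK,\qquad N=10d^3L.$$
Choose a small positive integer $U$ such that, with $\beta=8LN^{2g}U$,
$$3+\log3\beta\le U/(100d^3).\tag{3.1}$$
Put $\delta=\exp(-U)/(2L\beta)$. Then $1/\delta$ is moderate.

We claim that there are a unit $\xi$ of $k$ and a moderate integer $\kappa\ge1$ with
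$$\bigl|\log|\xi|_w+\kappa\ell_w\bigr|\le\delta\quad(w\mid\infty),\qquad |\xi-1|_v\le\delta.\tag{3.2}$$

The field $k$ is generated by the coefficients of the $\psi_{Q_i}$, which have small height. So its discriminant is moderate, and hence so is its regulator. By [BG, Lemma 1] it has fundamental units of moderate height. For each integer $i\ge0$ we can therefore choose a unit $\xi_i$ with $|\log|\xi_i|_w+i\ell_w|\le\Gamma$ for all $w\mid\infty$.

These discrepancies, together with $\arg\xi_i$ at $v$, lie in a box of moderate side and dimension at most $d^3+1$. Divide it into cells of side $\delta/4$. The number of cells is moderate, so two moderate indices $i'<i$ fall in the same cell. Then $\xi=\xi_i/\xi_{i'}$ and $\kappa=i-i'$ satisfy (3.2). Since $(\ell_w)\neq0$, the unit $\xi$ is not a root of unity.

**Step 2: the group and the functions.** Suppose $g\ge1$ and put $b=Q_1-Q_2\in A$. Write $W_z$ for the translate $W+z$. The bundle $\mathcal M_0=\mathcal O(W_b-W)$ lies in $\operatorname{Pic}^0(A)$ and restricts to $\mathcal O(Q_1-Q_2)$ on $C$.

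Let $G_0$ be the complement of its zero section. A rational section on $C$ with divisor $Q_1-Q_2$ gives a map $\sigma_0:C\setminus\{Q_1,Q_2\}\to G_0$. With origin $\sigma_0(Q_0)$, the variety $G_0$ is a commutative group, an extension of $A$ by $\mathbf G_m$.

Let $p:G\to A$ be its pull-back by $[N]$. Thus $G\subset A\times G_0$ is the complement of the zero section of $\mathcal M=[N]^*\mathcal M_0\cong\mathcal M_0^N$. It contains the finite subgroup $\Omega=A[N]\times\{0\}$. We write its law additively, and the action of $\mathbf G_m$ multiplicatively.

Let $Y=[N]^{-1}(C)$. This is the maximal abelian unramified cover $\pi:Y\to C$ of exponent $N$. Put $\sigma(z)=(z,\sigma_0(Nz))$. This maps $Y\setminus\pi^{-1}\{Q_1,Q_2\}$ to $G$, and maps $\pi^{-1}(Q_0)$ onto $\Omega$.

Put $J_0=4L\kappa N^{2g}$. We choose a sum $a$ of $g$ moderate points of $C$ such that
$$\Theta_j:=W_{a+jNb}\quad\text{misses }A[N]\qquad(0\le j\le J_0).$$
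This excludes a moderate number $n_0$ of translates of $-W$. Their inverse image in $C^g$ is a proper closed set, which meets each coordinate curve not contained in it in at most $gn_0$ points. So it cannot contain the $g$-th power of a set of $gn_0+1$ moderate points, and $a$ exists.

By the theorem of the square, $\mathcal O(\Theta_j-\Theta_0)\cong\mathcal M^j$. Hence there are rational functions $\varphi_j$ on $G$ with
$$\operatorname{div}\varphi_j=p^*(\Theta_j-\Theta_0),\qquad \varphi_j(u\gamma)=u^{-j}\varphi_j(\gamma)\ \ (u\in\mathbf G_m),\qquad \varphi_j(0)=1 .$$

If $g=0$, take instead $A=0$, $Y=C$, $G=\mathbf G_m$ and $\Omega$ trivial. Let $\sigma$ be the function with divisor $Q_1-Q_2$ and $\sigma(Q_0)=1$, and put $\varphi_j(u)=u^{-j}$ and $\Theta_j=0$. All that follows applies to this case too.

For $1\le J\le J_0$, let $\rho(J)$ be the dimension of the span of the vectors $(\varphi_j(\omega))_{0\le j<J}$, for $\omega\in\Omega$. This function is nondecreasing and lies between $1$ and $N^{2g}$. Let $J$ be the least positive integer with $J\ge4L\kappa\rho(J)$, and put $\rho=\rho(J)$. By minimality,
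$$J=4L\kappa\rho .$$
Let $\Phi=(\varphi_j)_{0\le j<J}$, and let $\mathcal R$ be the span of $\Phi(\Omega)$.

**Step 3: local estimates.** For $0\le l\le L$ and $\omega\in\Omega$, consider on $Y$ the functions
$$\varphi_{j,l,\omega}(z)=\varphi_j(l\sigma(z)+\omega).$$
Let $\Delta_{j,l,\omega}$ be the pull-back of $\Theta_j$ under $z\mapsto lz+p(\omega)$. It is a divisor on $Y$, because the image of $0$ is not on $\Theta_j$. Locally $\sigma$ is a regular map to $G$ multiplied by an equation of $\pi^*(Q_1-Q_2)$. Therefore
$$\operatorname{div}\varphi_{j,l,\omega}=\Delta_{j,l,\omega}-\Delta_{0,l,\omega}-jl\,\pi^*(Q_1-Q_2).\tag{3.3}$$
Since $W\cdot C=g$ and $[N]^*W\equiv N^2W$, we also have
$$\deg\Delta_{j,l,\omega}=l^2gN^{2g-2}.\tag{3.4}$$

We check that these objects are moderate. The function field of $Y$ is obtained from that of $C$ by adjoining $u_1^{1/N},\dots,u_{2g}^{1/N}$, where the divisors $N^{-1}\operatorname{div}u_i$ represent a basis of $A[N]$. By Lemmas 2.5(i) and 2.1(ii), the $u_i$ may be taken moderate.

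For suitable moderate integers $n_i$, the element $y+\sum n_iu_i^{1/N}$ is primitive over $\overline{\mathbf Q}(x)$. Its minimal equation is moderate, by the elimination bound quoted in Lemma 2.5. Multiplying the element by the leading coefficient makes this equation monic. So Lemmas 2.1–2.3 apply to $Y$, with moderate $B$ and the same function $x$.

By Lemma 2.1, a function on $Y$ is moderate if its divisor is moderate and it takes a finite nonzero value of moderate height at a moderate point. This applies to the $\psi_{Q_i}\circ\pi$.

For $l\ge1$, the image under $\pi$ of $\bigcup_\omega\operatorname{Supp}\Delta_{j,l,\omega}$ is the set $\{R\in C:lR\in[N]\Theta_j\}$. This set is therefore finite, and Lemma 2.5(ii) shows that the divisors (3.3) are moderate. As $\varphi_{j,1,0}(0)=1$, the function $\varphi_{j,1,0}$ is moderate. Its values $\varphi_j(\omega)$ on $\pi^{-1}(Q_0)$ then have moderate height. Since $\varphi_{j,l,\omega}(0)=\varphi_j(\omega)\neq0$, every $\varphi_{j,l,\omega}$ is moderate.

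By Cramer's rule there is a projector $\Pi$ onto $\mathcal R$ whose entries have moderate height. The coordinates of
$$(1-\Pi)\,\Phi(l\sigma(z)+\omega)$$
are moderate functions on $Y$. They vanish on $\pi^{-1}(Q_0)$, because $l\sigma(z)+\omega\in\Omega$ there.

Fix $P'\in Y$ above $P$. We may assume that it is not a zero or pole of any of the nonzero functions considered, since such points are moderate. Work in a number field containing $k$ over which everything is defined. From now on, $c_w\ge0$ denotes a family with $\sum d_wc_w$ moderate. A moderate number of such families can be added together.

Fix $(l,\omega)$, and put $\Delta=\Delta_{0,l,\omega}$ and $\gamma=l\sigma(P')+\omega$. If $\Delta=0$, put $\lambda_w=0$. Otherwise take a moderate multiple $m_0$ of $2g+1$ exceeding twice the genus of $Y$. A suitable combination of a basis of $L(m_0\Delta)$ is a moderate function $\psi$ with polar divisor $m_0\Delta$. Put $\lambda_w=m_0^{-1}\log^+|\psi(P')|_w$.

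The function $x$ has degree $dN^{2g}$ on $Y$, and $\log x(P)\le d\Lambda$. So Lemma 2.3 and (3.4) give
$$\sum_w d_w\lambda_w\le\frac{2gL^2}{N^2}\Lambda+\Gamma\le\frac{\Lambda}{100d^3}+\Gamma.\tag{3.5}$$

Apply Lemma 2.2 to $\varphi_{j,l,\omega}^{m_0}$, using (3.3) and Lemma 2.4(ii). This gives
$$\log|\varphi_j(\gamma)|_w\le\lambda_w+jl\,\ell_w\Lambda+c_w\qquad\text{for all }w.\tag{3.6}$$
A nonzero coordinate of $(1-\Pi)\Phi(l\sigma+\omega)$ has divisor at least $\pi^*(Q_0-JLQ_1)-\Delta$. The same argument gives, for the maximum norm,
$$\log\|(1-\Pi)\Phi(\gamma)\|_w\le\lambda_w-\Lambda+c_w\qquad\text{for }w\mid v.\tag{3.7}$$

**Step 4: a matrix of full rank.** Put
$$n=\lfloor\Lambda/\kappa\rfloor,\qquad D=\lfloor\Lambda/(UL\kappa)\rfloor,\qquad T=L\kappa D.$$
Then $n\ge LD$ and $JD=4\rho T$. Since $\Lambda$ is large, we also have
$$\Lambda/(2U)\le T\le\Lambda/U,\qquad T>qc_0J,\qquad nJ\le\beta T.\tag{3.8}$$

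Consider the matrix with entries
$$\varphi_j(l\sigma(P')+\omega)\;\xi^{lm}\binom m\tau,\qquad m=nj+\mu.\tag{3.9}$$
Its columns are indexed by $0\le j<J$ and $0\le\mu<D$. Its rows are indexed by $0\le l\le L$, $\omega\in\Omega$ and $0\le\tau<T$. We show that it has rank $JD$.

Let $\mathbf G=G\times\mathbf G_m$, which has dimension $q$, and let $X$ be the last coordinate. Let $\partial$ be the invariant vector field generating the subtorus $u\mapsto(u^{-n},u)$. Then $\partial(\varphi_jX^\mu)=m\,\varphi_jX^\mu$.

Compactify $G$ as a $\mathbf P^1$-bundle over $A$ with zero section $E_0$, and compactify $\mathbf G_m$ as $\mathbf P^1$. Degrees will refer to the ample bundle
$$\mathcal L=\mathcal O(3p^*\Theta_0+JE_0)\boxtimes\mathcal O(D).$$
Since $E_0$ is nef and $E_0^2\equiv0$, we have $\deg\mathbf G=c_0JD$.

We regard combinations of the $\varphi_jX^\mu$ as sections of $p^*\mathcal O(\Theta_0)$ on $\mathbf G$. For a set $\Sigma\subset\mathbf G$, let $\Sigma(r)$ be the set of sums of $r$ of its elements. The next lemma is a case of Philippon's theorem [P]. We include the argument because the constant matters.

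**Lemma 3.1.** *Let $\Sigma\subset\mathbf G$ be a finite set containing $0$, and let $T_0\ge0$ be an integer. Let $F\neq0$ be a combination of the $\varphi_jX^\mu$ such that $\partial^iF$ vanishes on $\Sigma(q)$ for all $i\le qT_0$. Then there is a connected algebraic subgroup $H\ne\mathbf G$ with*
$$(T_0+1)^{\varepsilon}\cdot\#\bigl((\Sigma+H)/H\bigr)\cdot\deg H\le c_0JD,\tag{3.10}$$
*where $\varepsilon=0$ if $\partial$ is tangent to $H$, and $\varepsilon=1$ otherwise.*

*Proof.* Let $Z_r$ be the set of $z$ such that $\partial^iF$ vanishes on $z+\Sigma(r)$ for all $i\le rT_0$. Then
$$\mathbf G\ne Z_0\supset Z_1\supset\dots\supset Z_q\ni0 .$$
So $\dim Z_r=\dim Z_{r+1}$ for some $r<q$. Let $V$ be a component of $Z_{r+1}$ of this dimension, and let $H$ be the identity component of its stabilizer.

Let $\mathcal I$ be the ideal sheaf generated by the translates of the $\partial^iF$, for $i\le rT_0$, by the points of $\Sigma(r)+V$. Its zero set is $\{z:z+V\subset Z_r\}$, a finite union of cosets of $H$. The generators and their first $T_0$ derivatives along $\partial$ vanish on $\Sigma+H$. Hence $\mathcal I$ has length at least $(T_0+1)^\varepsilon$ along each coset in $\Sigma+H$.

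For every translate $\Theta'$ of $\Theta_0$, the system $|3\Theta_0-\Theta'|$ has no base points. So $\mathcal I$ is generated by global sections of $\mathcal L$. Bézout's inequality with multiplicities ([P, Prop. 3.3]) bounds the sum of length times degree, over these cosets, by $\deg\mathbf G$. ///

Suppose now that the columns of (3.9) are dependent. The $\varphi_jX^\mu$ transform by distinct characters of $\mathbf G_m^2$, so a relation gives a nonzero combination $F$. Put
$$\mathbf z=(\xi^{-n}\sigma(P'),\xi),\qquad \Sigma=\{l\mathbf z+\omega:\ 0\le l\le K,\ \omega\in\Omega\}.$$
The relation says that $\partial^\tau F$ vanishes on $\Sigma(q)$ for all $\tau<T$. Lemma 3.1 applies with $T_0=\lfloor(T-1)/q\rfloor$, and $T_0+1\ge T/q$.

Let $H_0$ be the identity component of $H\cap\mathbf G_m^2$. Cutting the closure of $H$ with $\dim p(H)$ copies of $p^*\Theta_0$ shows that $\deg H\ge\deg H_0$. There are three cases.

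*Case A: $\dim H_0=2$.* Then $H$ is the inverse image of a proper abelian subvariety of $A$. So $\Omega$ meets at least $N^2>c_0$ of its cosets. As $\deg H_0=2JD$, this contradicts (3.10).

*Case B: $\dim H_0=1$.* Write $H_0=\{(u^{a_1},u^{a_2})\}$ with $a_1,a_2$ coprime, so that $\deg H_0=|a_1|J+|a_2|D$. If $\varepsilon=0$, then $\deg H\ge nJ\ge LJD$. If $\varepsilon=1$, the left side of (3.10) is at least $TJ/q\ge KJD$ when $a_1\neq0$, and at least $TD/q>c_0JD$ when $a_1=0$. Each possibility contradicts (3.10).

*Case C: $\dim H_0=0$.* Now $H$ is an abelian variety contained in $G\times\{1\}$, and $\varepsilon=1$. Let $\rho'$ be the number of its cosets which meet $\Omega$. Since $\xi$ is not a root of unity, $\Sigma$ meets $(K+1)\rho'$ cosets.

On each coset $p^*\mathcal O(\Theta_0)$ is ample, and by Riemann–Roch it has at most $\deg H$ independent sections. So the vectors $\Phi(\omega)$ from one coset span a space of dimension at most $\deg H$. Hence $\rho\le\rho'\deg H$. The left side of (3.10) is then at least $TK\rho/q=5c_0\rho T$, while the right side is $4c_0\rho T$. This is again a contradiction.

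Thus (3.9) has a nonzero minor $\mathcal D$ of order $JD$.

**Step 5: the product formula.** Recall that $\lambda_w$ depends on the row, and that (3.5) holds for every row. Note also that $0\le m<nJ\le\beta T$.

At a finite place, (3.6) bounds the entries of a row by $\exp(\lambda_w+c_w)$.

At an archimedean place, (3.2) and (3.8) give
$$jl\,\bigl|\ell_w\Lambda+n\log|\xi|_w\bigr|\le JL(\kappa+n\delta)\le\Gamma+T,$$
$$l\mu\log|\xi|_w\le2T,\qquad \binom m\tau\le(3\beta)^T .$$
By (3.6), the entries of a row are therefore at most
$$B_w:=\exp\bigl(\lambda_w+c_w+T(3+\log3\beta)\bigr).$$

At a place $w\mid v$ we gain more. Here $|\xi^l-1|_w\le2L\delta=\exp(-U)/\beta$. So in the expansion
$$\xi^{lm}=\sum_{i\ge0}\binom mi(\xi^l-1)^i$$
the $i$-th term is at most $T^i\exp(-iU)/i!$. Let $p_l(m)$ be the sum of the terms with $i<T$. It is a polynomial in $m$ of degree less than $T$, and
$$|p_l(m)|_w\le\exp T,\qquad |\xi^{lm}-p_l(m)|_w\le\exp(T-UT)\le\exp(T-\Lambda/2).$$

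Split each row into a main part, with entries
$$(\Pi\Phi(\gamma))_j\;p_l(m)\binom m\tau,$$
and a remainder. Recall that $\ell_w=0$ here. By (3.6) and (3.7), after enlarging $c_w$, the main part is bounded by $B_w$ and the remainder by $B_w\exp(-\Lambda/2)$.

All main parts lie in the span of the vectors $\bigl(r_j\,(nj+\mu)^i\bigr)_{j,\mu}$, with $r\in\mathcal R$ and $0\le i<2T$. This span has dimension at most $2\rho T=JD/2$. When we expand $\mathcal D$ by multilinearity, every nonzero term therefore contains at least $JD/2$ remainders.

Apply the product formula to $\mathcal D$ and divide by $JD$. The places above $v$ have total weight $d_v\ge d^{-3}$. Using (3.5), we obtain
$$0\le\frac{\Lambda}{100d^3}+T(3+\log3\beta)+\log(2JD)+\Gamma-\frac{\Lambda}{4d^3}.$$
By (3.1) and (3.8) the second term is at most $\Lambda/(100d^3)$, and $JD\le\Gamma\Lambda$. Hence $\Lambda\le5d^3(\Gamma+\log\Lambda)$. So $\Lambda$ is moderate, and so is $\log\max(|x|,|y|)$. ///

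*Proof of Theorem 1.* Normalize $f$ as in §2. For each integer $0\le x\le\Gamma_0$, find the integer roots of $f(x,\cdot)$. This takes moderate time.

By Lemma 2.4, any other solution satisfies $y=\eta(t)$ with $t=x^{-1/e}$, for one of at most $d$ real Puiseux series $\eta$. If such a solution exists, the points at infinity are all conjugate. There are at least three of them, so $e\le d/3$.

We treat each real series with $e\le d/3$ in turn. Its first $s^{O(1)}$ coefficients can be computed exactly in polynomial time ([W]). By the Main Theorem it suffices to search a moderate number of ranges
$$t_0/2\le t\le t_0,\qquad t_0=2^{-j}.$$

Let $V$ be the lattice of integer polynomials of total degree at most $3d$ and of degree less than $d$ in $y$. Its rank is $\nu=(5d^2+3d)/2$. For $F\in V\otimes\mathbf R$ write
$$F(t^{-e},\eta(t))=\sum_iL_i(F)\,t^i .$$
This series is nonzero when $F\ne0$, and its order lies between $-3de\ge-d^2$ and $3d^2$. Exactly $\nu$ orders $i_1<\dots<i_\nu$ occur. As in [CZ1], their sum is positive:
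$$\sum_a i_a\ge\nu\Bigl(\frac{\nu-1}2-d^2\Bigr)\ge\nu.\tag{3.11}$$

The forms $L_{i_a}$ are independent, and are found by linear algebra. Their coefficients have small height and lie in a real field of degree at most $d$. So their matrix and its inverse have moderate entries.

Each $L_i$ is a combination of the $L_{i_a}$ with $i_a\le i$. By (2.1), the coefficients of this combination are at most $\Gamma^{|i|+1}$. Summing a geometric series, we obtain for $t_0\le1/\Gamma$
$$|F(t^{-e},\eta(t))|\le\Gamma\max_a|L_{i_a}(F)|\,t_0^{i_a}\qquad(t_0/2\le t\le t_0).\tag{3.12}$$

By (3.11), the vectors $(L_{i_a}(F)t_0^{i_a})_a$, for $F\in V$, form a lattice of determinant at most $\Gamma t_0^\nu$. Approximate its matrix by a rational one with $js^{O(1)}$ digits, so that all lengths change by a factor of at most $2$. The algorithm of [LLL] then finds, in time $(js)^{O(1)}$, a nonzero $F\in V$ for which the right side of (3.12) is at most $\Gamma t_0$.

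After enlarging $\Gamma_0$, this is less than $1$ in every range that has to be searched. At an integer solution in the range, the value of $F$ is an integer, so it is zero. The $x$-coordinate is therefore a root of the nonzero polynomial $\operatorname{Res}_y(f,F)$. We find its integer roots, and the corresponding $y$, in time $(js)^{O(1)}$.

The total time is moderate. Undoing the normalization and discarding non-integral points gives the list of solutions. ///

*Proof of Corollary 1.* Factor $f$ over $\mathbf Q$ and test the factors for absolute irreducibility. Both tasks take polynomial time ([K1], [K2]). Every factor has small size and a squarefree leading form.

If a factor is not absolutely irreducible, its rational zeros lie on two conjugate components. They are singular points, and are found by resultants.

An absolutely irreducible factor of degree $d'$ has exactly $d'$ points at infinity. If $d'\ge3$, Theorem 1 applies. If $d'\le2$, solvability is in NP by Lagarias [La], and so is decidable in exponential time. ///
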